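\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\rem}{\mathrm{rem}}
\newcommand{\Pref}{\Phi^{\mathrm{ref}}}

\title[Large solutions of the Vlasov--Riesz system]{Modified scattering and clustering for large solutions of the Vlasov--Riesz and Vlasov--Poisson systems}
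\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long-time behavior of every compactly supported classical solution of the three-dimensional Vlasov equation with potential $\lambda|x|^{-\alpha}$, $0<\alpha\le1$. No smallness, symmetry or sign is assumed, so the gravitational Vlasov--Poisson system is included. Each solution has an asymptotic velocity distribution and splits into radiation, which exhibits modified scattering in $L^1$, and a remainder. Every part of the solution that disperses faster than the parabolic rate $t^{-6/(2+\alpha)}$ belongs to the radiation. In the attractive case, the time-averaged virial theorem holds for all solutions, and the binding energy is controlled, with the sharp constant, by the atoms of the asymptotic velocity distribution. As an application, configurations of several rapidly receding galaxies of nearly minimal energy are stable for all future times.
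\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model description}

This article concerns the Vlasov--Riesz system
\begin{equation}\label{eq:VR}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\E\cdot\nabla_vf=0,\qquad f(0)=f_0,\\
&\E=\K*\rho,\qquad \rho(t,x)=\int_{\R^3}f(t,x,v)\,dv,
\end{aligned}
\right.
\end{equation}
for a distribution $f(t,x,v)\ge0$ on $\R^3\times\R^3$, where
\[
\K=-\nabla w,\qquad w(x)=\frac{\lambda}{|x|^\alpha},\qquad 0<\alpha\le1 .
\]
The force is repulsive for $\lambda=1$ and attractive for $\lambda=-1$. The endpoint $\alpha=1$ is the Vlasov--Poisson system of plasma physics or stellar dynamics. For these exponents the interaction is long-range, and free transport has to be corrected before it can describe escaping particles.

For small data the picture is by now clear. When $\alpha=1$, global existence and decay go back to Bardos and Degond \cite{BD}, and modified scattering was proved in \cite{CK,IPWW,FOPW}. Huang and Kwon \cite{HK} reached $\alpha<1$ close to $1$. Hong and Pankavich \cite{HP} covered $\frac12<\alpha<1$ by means of modified wave operators for the characteristic flow, and Huang and Xie \cite{HX} recently treated the range $0<\alpha\le\frac12$ as well. All these solutions disperse completely, with $\|\rho(t)\|_{L^\infty}\lesssim t^{-3}$.

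Large solutions of the Vlasov--Poisson system have long been known to be global \cite{Pf,Sch,LP}, but their asymptotic behavior is poorly understood. In the repulsive case the potential energy decays \cite{IR,Per}. Modified scattering is known under spherical symmetry \cite{Horst,Pan1}, or under the a priori assumption $\|\E(t)\|_{L^\infty}\lesssim t^{-p}$ with $p>\frac53$ \cite{Pan2}; see \cite{Big} for the stability of scattering solutions. In the attractive case complete dispersion is false, since there are orbitally stable steady galaxies \cite{GR,LMR} and time-periodic solutions \cite{Kurth}. Several notions of dispersion for this case are compared in \cite{CCSS}. By analogy with the $N$-body problem \cite{MS,DG} and with soliton resolution for dispersive equations \cite{Tao}, one expects a general solution to break up into receding clusters and radiation. To our knowledge, no result in this direction was available for general large data. It was not even known that a gravitating system has a limiting distribution of $x/t$.

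\subsection{Statement of the main results}

Throughout, $0\le f_0\in C_c^1(\R^6)$, and $f$ is the global classical solution of \eqref{eq:VR} (Proposition~\ref{prop:GWP}). Its mass $M=\iint f$ and its energy
\[
\En(f)=\frac12\iint|v|^2f\,dx\,dv+U,\qquad U=\frac12\iint w(x-y)\rho(x)\rho(y)\,dx\,dy,
\]
are conserved. We write $\Phi(t)z=(\X(t,z),\V(t,z))$ for the characteristic starting from $z\in\R^6$, so that $f(t)=f_0\circ\Phi(t)^{-1}$. A Borel set $A\subset\R^6$ of initial conditions determines a part of the solution,
\[
f_A(t)=(f_0\one_A)\circ\Phi(t)^{-1},\qquad \rho_A=\int f_A\,dv .
\]
Finally, we set
\[
d\mu_t(q)=t^3\rho(t,tq)\,dq,\qquad \ell(t)=\int_1^ts^{-\alpha}\,ds .
\]
Thus $\mu_t$ is the distribution of $x/t$.

\begin{theorem}[Modified scattering for arbitrary data]\label{thm:main}
Let $0<\alpha\le1$ and $\lambda=\pm1$. For every $0\le f_0\in C^1_c(\R^6)$ the following statements hold.
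\begin{enumerate}[$(1)$]
\item \emph{(Asymptotic velocities)} As $t\to\infty$, $\mu_t$ converges weakly to a measure $\mu$ of mass $M$, and $\int|q|^2d\mu_t\to\int|q|^2d\mu<\infty$.

\item \emph{(Radiation)} Let $\A_\infty=\K*\mu$. There is a reference flow
\[
\Pref(t)(x,v)=(x+\xi(t,v),v),\qquad t\ge T_0,
\]
with $\|t^{-1}\nabla_v\xi-\mathbb I_3\|\le\frac14$ and
\begin{equation}\label{eq:Dollard}
\frac{\xi(t,v)-tv}{\ell(t)}\longrightarrow-\A_\infty(v)\qquad\text{locally in measure},
\end{equation}
together with a Borel set $\Sc\subset\R^6$ and a profile $f^+\in L^1\cap L^\infty(\R^6)$, such that $f^\rad=f_\Sc$ and $f^\rem=f-f^\rad$ satisfy
\begin{align}
\big\|f^\rad\big(t,\Pref(t)(x,v)\big)-f^+(x,v)\big\|_{L^1(\R^6)}&\longrightarrow0,\label{eq:scat}\\
\big\|f^\rem\big(t,\Pref(t)(x,v)\big)\big\|_{L^1(Q)}&\le C_Q\,t^{-\alpha/4}\label{eq:rem}
\end{align}
for each bounded set $Q$. In particular, $f(t)\circ\Pref(t)\to f^+$ in $L^1_{\mathrm{loc}}(\R^6)$.

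\item \emph{(Completeness)} The set $\Sc$ is an increasing union of sets $A$ with $\|\rho_A(t)\|_{L^\infty}\lesssim t^{-3}$. Conversely, if a Borel set $A$ satisfies
\begin{equation}\label{eq:faster}
\|\rho_A(t)\|_{L^\infty}\lesssim t^{-\frac6{2+\alpha}-\varepsilon}\qquad\text{for some }\varepsilon>0,
\end{equation}
then $f_A\le f^\rad$ almost everywhere. If \eqref{eq:faster} holds for $A=\R^6$, then $f^\rem=0$ and $\|\rho(t)\|_{L^\infty}\lesssim t^{-3}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with the small-data theory]
To leading order, $\Pref$ is the flow used in \cite{HP}. The difference is that $\A_\infty$ is now generated by all of the mass, including the part that does not scatter. Lower-order terms of $\xi$ are needed in general, and they are constructed in Section~\ref{sec:ref}. By $(3)$, the splitting $f=f^\rad+f^\rem$ does not depend on that construction.
\end{remark}

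\begin{remark}[The parabolic threshold]
Take for $A$ the set of $z$ such that $\rho(t,\X(t,z))\le Lt^{-6/(2+\alpha)-\varepsilon}$ for all $t\ge L$. Then $(3)$ gives an alternative for almost every particle: either it scatters, or
\[
\limsup_{t\to\infty}\,t^{\frac6{2+\alpha}+\varepsilon}\rho(t,\X(t,z))=\infty\qquad\text{for all }\varepsilon>0 .
\]
The exponent corresponds to the radius $t^{2/(2+\alpha)}$ of a marginally bound cloud. This parallels the alternative between linear and parabolic separation in celestial mechanics \cite{MS}. For $\alpha=1$ the threshold is attained by the zero-energy solution of Kurth \cite{Kurth}, a ball of density $\sim t^{-2}$ that does not scatter; its distribution function is, however, unbounded.
\end{remark}

Under spherical symmetry the remainder is a single cluster.

\begin{corollary}[Spherically symmetric data]\label{cor:radial}
If in addition $f_0(Ox,Ov)=f_0(x,v)$ for all rotations $O$, then $f^\rem(t)$ vanishes almost everywhere outside $\{|x|\le C\langle t\rangle^{2/(2+\alpha)}\}$, and
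\[
\mu=\|f^\rem\|_{L^1}\,\delta_0+\Big(\int f^+(x,v)\,dx\Big)dv .
\]
\end{corollary}

We now turn to the attractive case without symmetry. An atom of $\mu$ represents a cluster, that is, a positive amount of mass at distance $o(t)$ from a uniformly moving point. Fix $F\ge\|f_0\|_{L^\infty}$, $F>0$, and let
\[
b(m)=-\inf\Big\{\En(g):\ 0\le g\le F,\ \iint g=m,\ \operatorname{supp}g\text{ compact}\Big\}
\]
be the largest binding energy of a galaxy of mass $m$. We will see that
\begin{equation}\label{eq:b}
b(m)=c_0m^\gamma,\qquad \gamma=\frac{12-5\alpha}{6-3\alpha}>1,\qquad 0<c_0<\infty .
\end{equation}
For a finite measure $\sigma$, put $\B(\sigma)=\sum_qb(\sigma(\{q\}))$, the sum being over its atoms.

\begin{theorem}[Clusters and the virial theorem]\label{thm:cluster}
Let $0<\alpha\le1$ and $\lambda=-1$, and define the binding energy $\En_{\mathrm b}=\frac12\int|q|^2d\mu-\En(f_0)$. Then
\begin{equation}\label{eq:binding}
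0\le\En_{\mathrm b}\le\B(\mu).
\end{equation}
Moreover, with $\mathcal T(t)=\frac12\iint|v-\frac xt|^2f\,dx\,dv$, we have as $t\to\infty$
\begin{equation}\label{eq:virial}
\mathcal T(t)+U(t)\to-\En_{\mathrm b},\qquad
\frac1t\int_1^t\mathcal T\,ds\to\frac{\alpha\En_{\mathrm b}}{2-\alpha},\qquad
\frac1t\int_1^tU\,ds\to-\frac{2\En_{\mathrm b}}{2-\alpha}.
\end{equation}
In particular, if $\En(f_0)<0$, then $\mu$ has an atom of mass at least $\big(|\En(f_0)|/(c_0M)\big)^{1/(\gamma-1)}$.
\end{theorem}

Any finite number of clusters can occur, and they occur in a stable way.

\begin{theorem}[Stability of receding galaxies]\label{thm:multi}
Let $0<\alpha\le1$, $\lambda=-1$ and $N\ge2$. Fix masses $M_1,\dots,M_N>0$ with sum $M_*$, and velocities $v_1,\dots,v_N$. Suppose that for some unit vector $\omega_0$,
\[
d:=\min_{i\ne j}|\omega_0\cdot(v_i-v_j)|>\sqrt{8b'(M_*)} .
\]
For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $T\ge1/\eta$, and let $f$ be the solution with
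\[
f(T,x,v)=\sum_{j=1}^Ng_j(x-Tv_j,v-v_j),
\]
where $g_j\in C_c^1(\R^6)$ is supported in $\{|x|\le\eta T\}$, $0\le g_j\le F$, and
\[
\Big|\iint g_j-M_j\Big|+\Big|\iint vg_j\Big|\le\eta,\qquad \En(g_j)\le-b(M_j)+\eta .
\]
Then, for all $t\ge T$ and all $j$, the function $f_j(t)=f(t,x,v+v_j)\one_{|x-tv_j|<dt/2}$ satisfies
\[
\Big|\iint f_j(t)-M_j\Big|\le\varepsilon,\qquad \En(f_j(t))\le-b(M_j)+\varepsilon .
\]
Furthermore, $\mu$ has an atom of mass at least $M_j-\varepsilon$ within distance $\varepsilon$ of each $v_j$.
\end{theorem}

Admissible $g_j$ exist for every $\eta$ once $T$ is large, as one sees by mollifying a minimizing sequence for $b(M_j)$. Theorem~\ref{thm:multi} is a kinetic counterpart of the multi-soliton stability theorem of Martel, Merle and Tsai \cite{MMT}. It also shows that the constant in \eqref{eq:binding} is sharp.

\begin{remark}[What is not proved]
These results are a weak form of soliton resolution. Without symmetry, we do not exclude that $f^\rem$ contributes a non-atomic part to $\mu$. For the same reason we do not prove that $f^\rem=0$ when $\lambda=1$, so the optimal decay of large plasmas is not settled here. Nor do we claim that a cluster converges to a steady state.
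\end{remark}

The small-data arguments rest on pointwise decay of $\nabla\E$, which fails in the presence of a galaxy. We use two substitutes, both indifferent to the sign of the force.

The first is an adaptive softening of the field. We decompose $\E$ into dyadic scales, and switch off a scale wherever the local mass is large enough to affect the relative motion of particles. The softened field decays as it would for small data. It therefore generates a reference flow by the Hamilton--Jacobi construction of long-range scattering theory \cite{Hor,DG}. Liouville's theorem shows that most trajectories near this flow never enter a region where the softening is active, and Cook's method \cite{Cook} then gives a wave operator. We formulate this with the finite-time wave operators of \cite{HP}. Injectivity of the limit comes from a maximal function estimate in the manner of Crippa and De Lellis \cite{CDL}.

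The second replaces the pseudo-conformal estimate of \cite{IR,Per}, which gives no decay for attractive forces. We cut the system by a plane and let a variational problem choose its position. An optimal plane necessarily passes through a region of low density, so that the force between the two sides is integrable in time. The optimal value is then an almost convex function of $t$. This is a continuum version of Graf's convex function in $N$-body scattering \cite{Graf,Der}. Its constants depend only on the mass, the energy and $\|f_0\|_{L^\infty}$, and this uniformity is what leads to Theorem~\ref{thm:multi}.

\subsection{Organization of the paper}
Section~\ref{sec:GWP} collects the global theory. Section~\ref{sec:wave} constructs the reference flow and the modified wave operator, and Section~\ref{sec:tidal} characterizes the trajectories that scatter. The convexity estimate and the existence of $\mu$ are in Section~\ref{sec:cut}. Theorem~\ref{thm:main} and Corollary~\ref{cor:radial} are proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:cluster} and~\ref{thm:multi} in Section~\ref{sec:galaxies}.

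\subsection{Notation}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $Q_L=\{|x|\le L,\ |v|\le L\}$, and $d\m=f_0\,dz$. Lebesgue measure is denoted by $|\cdot|$. A dyadic number is an integer power of $2$. We fix a smooth radial function $0\le\chi\le1$ on $\R^3$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Weak convergence of measures is tested against bounded continuous functions. For a measure $\sigma$ on $\R^3$ we put $m_2(\sigma)=\int|q|^2d\sigma$. Constants may depend on the solution unless stated otherwise.

\section{Global well-posedness with energy bounds}\label{sec:GWP}

We recall two standard inequalities \cite{Rein}. If $0\le g\le F$ has spatial density $\rho_g$, then
\begin{equation}\label{eq:53}
\|\rho_g\|_{L^{5/3}}\lesssim F^{2/5}\Big(\iint|v|^2g\Big)^{3/5}.
\end{equation}
For $0<s\le2$, the Hardy--Littlewood--Sobolev inequality and interpolation give
\begin{equation}\label{eq:HLS}
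\iint\frac{\rho_g(x)\rho_g(y)}{|x-y|^s}\,dx\,dy\lesssim\|\rho_g\|_{L^1}^{2-\frac{5s}6}\|\rho_g\|_{L^{5/3}}^{\frac{5s}6}.
\end{equation}
With $s=\alpha$, the potential energy is thus bounded by a constant times the kinetic energy to the power $\alpha/2<1$.

\begin{proposition}[Global solutions]\label{prop:GWP}
The system \eqref{eq:VR} has a unique classical solution for $t\in\R$. It is compactly supported on bounded time intervals, each $\Phi(t)$ is a measure-preserving $C^1$ diffeomorphism of $\R^6$, and
\begin{equation}\label{eq:apriori}
\sup_t\Big(\iint|v|^2f\,dx\,dv+\|\rho(t)\|_{L^{5/3}}\Big)\le C,
\end{equation}
where $C$ depends only on $\alpha$ and upper bounds for $M$, $\|f_0\|_{L^\infty}$ and $\En(f_0)$.
\end{proposition}

\begin{proof}
For $\alpha=1$ this is the theorem of Pfaffelmoser and Schaeffer \cite{Pf,Sch}. We recall why their argument also covers $\alpha<1$. The usual iteration \cite{Rein} gives a local solution, which continues as long as velocities stay bounded. It is simpler for $\alpha<1$, because then $\|\nabla\E\|_{L^\infty}\lesssim\|\rho\|_{L^1\cap L^\infty}$. Energy conservation and \eqref{eq:53}--\eqref{eq:HLS} give \eqref{eq:apriori}.

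Let $P=P(t_1)$ be one plus the largest speed on the support up to time $t_1$. Since $|\K|\lesssim1+|x|^{-2}$, a density bounded by $\rho$ and by $Cp^3$, $p\ge1$, creates a field of size $O(p^{4/3})$. Take $p=P^{3/4}$ and $\Delta=cP^{-7/12}$ with $c$ small. On an interval $J\subset[0,t_1]$ of length at most $\Delta$, velocities change by at most $p/8$.

Fix a characteristic. The particles whose velocity at the start of $J$ is within $p$ of zero, or of the velocity of this characteristic, exert a force $O(P)$ on it. So do those within distance $r=P^{-2}$. The others have mass $O(p^{-2})$, and $\int_J\min(r^{-2},|\X-\X'|^{-2})\,ds\lesssim(rp)^{-1}$ for each of them. Hence $\int_J|\E(s,\X(s))|\,ds\lesssim\Delta P+P^{-1/4}\lesssim\Delta P$. It follows that
\[
P(t_1)\le P(t_0)+C(t_1-t_0)P(t_1)+CP(t_1)^{5/12},
\]
which excludes blow-up in finite time. Negative times follow by reversibility.
\end{proof}

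\section{Construction of the modified wave operator for characteristic flows}\label{sec:wave}

\subsection{Construction of the modified reference flow}\label{sec:ref}

For dyadic $r$, define
\[
\K_r=\big(\chi(\cdot/2r)-\chi(\cdot/r)\big)\K,\qquad \phi_r(x)=e^{-\langle x/r\rangle},\qquad n_r(t,x)=(\phi_r*\rho(t))(x).
\]
The function $n_r$ measures the mass within distance about $r$ of $x$. Since $r|\nabla\phi_r|\le\phi_r$, we have
\begin{equation}\label{eq:pieces}
|\K_r*\rho|+r|\nabla\K_r*\rho|\lesssim r^{-1-\alpha}n_r,\qquad r|\nabla n_r|\le n_r\le M .
\end{equation}
Let $0\le\theta\le1$ be smooth, with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. For dyadic $\tau\ge1$ and $\tau\le t<2\tau$, the \emph{softened field} is
\begin{equation}\label{eq:soft}
\E^\sharp(t,x)=\sum_{\substack{r\text{ dyadic}\\ r\ge\sqrt\tau}}\theta\bigg(\frac{n_r(t,x)}{\tau^{-2-\alpha/4}\,r^{2+\alpha}}\bigg)(\K_r*\rho)(t,x).
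\end{equation}
By \eqref{eq:pieces}, the gradient of the cutoff factor is $O(1/r)$. Hence the $r$-th term, and $r$ times its gradient, are both $O(\min\{\tau^{-2-\alpha/4}r,\ r^{-1-\alpha}\})$. Summing separately over $r\le\tau$ and $r>\tau$, we obtain
\begin{equation}\label{eq:softbounds}
\|\E^\sharp(t)\|_{L^\infty}\lesssim t^{-1-\delta},\qquad \|\nabla\E^\sharp(t)\|_{L^\infty}\lesssim t^{-2-\delta},\qquad \delta:=\frac\alpha8 .
\end{equation}
Fix a dyadic $T_0\ge1$ such that $\int_{T_0}^\infty t\|\nabla\E^\sharp(t)\|_{L^\infty}dt\le\frac1{10}$ and $T_0^{3\alpha/4}\ge M$. The second condition ensures that the cutoff factor equals $1$ whenever $r>\tau\ge T_0$.

\begin{lemma}[Reference flow]\label{lem:ref}
There is a continuous function $\xi:[T_0,\infty)\times\R^3\to\R^3$, of class $C^1$ on each dyadic time strip, such that
\begin{gather}
\partial_t\xi+\nabla_v\xi\;\E^\sharp(t,\xi)=v,\label{eq:HJ}\\
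\|t^{-1}\nabla_v\xi-\mathbb I_3\|\le\tfrac14,\qquad |\xi(t,v)-tv|\lesssim t^{1-\delta}.\label{eq:xi}
\end{gather}
\end{lemma}

\begin{proof}
For $u\in\R^3$, solve $\ddot Y=\E^\sharp(t,Y)$ with $Y(T_0)=T_0u$ and $\dot Y(T_0)=u$. The matrix $J=t^{-1}\nabla_uY$ satisfies
\[
J(t)=\mathbb I_3+\int_{T_0}^t\Big(1-\frac st\Big)s\,\nabla\E^\sharp\,J(s)\,ds,\qquad
\nabla_u\dot Y(t)=\mathbb I_3+\int_{T_0}^ts\,\nabla\E^\sharp\,J(s)\,ds .
\]
Thus $\|J\|\le\frac{10}9$, and both matrices are within $\frac19$ of $\mathbb I_3$. In particular, $u\mapsto\dot Y(t,u)$ is a diffeomorphism of $\R^3$, and we may define $\xi$ by $\xi(t,\dot Y(t,u))=Y(t,u)$. Differentiating this identity in $t$ gives \eqref{eq:HJ}. Differentiating it in $u$ gives
\[
t^{-1}\nabla_v\xi-\mathbb I_3=(J-\nabla_u\dot Y)(\nabla_u\dot Y)^{-1},
\]
whose norm is at most $\frac29\cdot\frac98=\frac14$. Finally, $Y-t\dot Y=-\int_{T_0}^ts\,\E^\sharp\,ds=O(t^{1-\delta})$.
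\end{proof}

\subsection{Finite-time modified wave operator}

With $\Pref(t)(x,v)=(x+\xi(t,v),v)$, we define
\[
\W(t)=\Pref(t)^{-1}\circ\Phi(t)=(\Y(t),\V(t)),\qquad \Y=\X-\xi(t,\V).
\]
Each $\W(t)$ is a measure-preserving bijection of $\R^6$. By \eqref{eq:HJ},
\[
\dot\Y=\nabla_v\xi(t,\V)\,\big(\E^\sharp(t,\xi(t,\V))-\E(t,\X)\big).
\]
Writing $\mathbf R=\E-\E^\sharp$ and using \eqref{eq:softbounds} and \eqref{eq:xi}, we get
\begin{equation}\label{eq:Wdot}
|\dot\Y|+|\dot\V|\lesssim t\,|\mathbf R(t,\X)|+t^{-1-\delta}(1+|\Y|).
\end{equation}
The \emph{scattering set} and the \emph{modified wave operator} are defined by
\[
\Sc=\Big\{z\in\R^6:\ \W^+z:=\lim_{t\to\infty}\W(t)z\ \text{ exists}\Big\},\qquad \W^+=(\Y^+,\V^+).
\]
Note that $\Sc$ may contain trajectories that carry no mass.

The field $\mathbf R$ need not decay uniformly in $x$. It is, however, small along most members of any family of trajectories that disperses at the free rate.

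\begin{lemma}[The softening is rarely felt]\label{lem:key}
Let $T\ge T_0$ and $L\ge1$. Let $(A_t)_{t\ge T}$ be a nonincreasing, jointly measurable family of subsets of $\R^6$ such that
\begin{equation}\label{eq:free}
\sup_{z\in A_t}|\V(t,z)|\le L,\qquad \sup_x\big|\{v:(x,v)\in\Phi(t)A_t\}\big|\le Lt^{-3}.
\end{equation}
Then, for all $z$ outside a set of measure at most $C_LT^{-\alpha/4}$,
\[
\int_T^\infty\one_{A_t}(z)\,t\,|\mathbf R(t,\X(t,z))|\,dt\le T^{-\alpha/4}.
\]
\end{lemma}

\begin{proof}
By Liouville's theorem and \eqref{eq:free}, every $\varphi\ge0$ satisfies
\begin{equation}\label{eq:avg}
\int_{A_t}\varphi(\X(t,z))\,dz\le Lt^{-3}\|\varphi\|_{L^1}.
\end{equation}
Let $\tau>T/2$ be dyadic, let $I=[\tau,2\tau)\cap[T,\infty)$, and let $t_1$ be the left endpoint of $I$. Fix a dyadic $r\in[\sqrt\tau,\tau]$. If $t\in I$ and $z\in A_t$, then $n_r(t,\X(t,z))$ is at most
\[
H(z):=\one_{A_{t_1}}(z)\,n_r(t_1,\X(t_1,z))+\int_I\one_{A_s}(z)\Big|\frac d{ds}n_r(s,\X(s,z))\Big|\,ds .
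\]
For $z\in A_s$, the derivative here is bounded by
\[
\frac1r\iint\phi_r(\X(s,z)-y)\,(L+|v|)\,f(s,y,v)\,dy\,dv .
\]
Therefore \eqref{eq:avg} and \eqref{eq:apriori} give $\int H\,dz\le C_L(\tau^{-3}r^3+\tau^{-2}r^2)\le C_L\tau^{-2}r^2$. By Chebyshev's inequality,
\[
\big|\{H>\tau^{-2-\alpha/4}r^{2+\alpha}\}\big|\le C_L\,\tau^{\alpha/4}r^{-\alpha}.
\]
Summing over $r\ge\sqrt\tau$ and then over $\tau$, we obtain an exceptional set of measure at most $C_LT^{-\alpha/4}$.

If $z\in A_t$ lies outside this set, then all cutoff factors in \eqref{eq:soft} equal $1$ at $(t,\X(t,z))$. At such a point $\mathbf R$ coincides with
\[
\mathbf R_0(t)=\big(\chi(\cdot/r_0)\K\big)*\rho(t),
\]
where $r_0$ is the least dyadic number with $r_0\ge\sqrt\tau$. Since $\|\mathbf R_0(t)\|_{L^1}\lesssim r_0^{2-\alpha}\lesssim t^{1-\alpha/2}$, \eqref{eq:avg} yields
\[
\int_T^\infty\!\!\int_{A_t}t\,|\mathbf R_0(t,\X(t,z))|\,dz\,dt\le C_LT^{-\alpha/2}.
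\]
A second application of Chebyshev's inequality completes the proof.
\end{proof}

By \eqref{eq:xi}, the set $\{v:|x-\xi(t,v)|\le L\}$ has diameter at most $8L/(3t)$. Consequently, trajectories for which $\W(t)z$ stays in $Q_L$ satisfy \eqref{eq:free}, with a larger constant. This applies to the sets
\[
\Sc_L=\{z\in\Sc:\ \W(t)z\in Q_L\ \text{ for all }t\ge L\},\qquad L\in\mathbb N,\ L\ge T_0,
\]
which have finite measure and increase to $\Sc$.

\begin{proposition}[Modified wave operator]\label{prop:wave}
The following statements hold.
\begin{enumerate}[$(1)$]
\item Let $L\ge1$, and let $T$ be large depending on $L$. Except for a set of measure at most $C_LT^{-\alpha/4}$, every $z$ with $\W(T)z\in Q_L$ belongs to $\Sc$ and satisfies $|\W^+z-\W(T)z|\le C_LT^{-\delta}$.
\item Up to null sets, $\W^+:\Sc\to\R^6$ is a measure-preserving bijection.
\item If $0\le h\in L^1\cap L^\infty(\R^6)$ vanishes outside $\Sc$, then $h\circ\W(t)^{-1}\to h\circ(\W^+)^{-1}$ in $L^1(\R^6)$.
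\end{enumerate}
\end{proposition}

\begin{proof}
For $(1)$, apply Lemma~\ref{lem:key} to
\[
A_t=\{z:\W(s)z\in Q_{L+1}\text{ for }T\le s\le t\}.
\]
Let $\W(T)z\in Q_L$, with $z$ outside the exceptional set. By \eqref{eq:Wdot}, the path $\W(t)z$, $t\ge T$, has length at most $C_LT^{-\delta}<1$ up to its first exit from $Q_{L+1}$. Hence it never exits, and it converges.

For $(2)$, let $0\le\varphi\in C_c(\R^6)$. Fatou's lemma gives $\int_\Sc\varphi(\W^+z)\,dz\le\int\varphi$. On the other hand, $(1)$ and the uniform continuity of $\varphi$ give, as $T\to\infty$,
\[
\int\varphi=\int\varphi(\W(T)z)\,dz\le\int_\Sc\varphi(\W^+z)\,dz+o(1).
\]
Thus $\W^+$ pushes Lebesgue measure on $\Sc$ forward to Lebesgue measure on $\R^6$.

To prove injectivity, let $\mathcal M(t,\cdot)$ be the Hardy--Littlewood maximal function of $|\nabla\E(t)|$. We use the classical inequality (see \cite{CDL})
\[
|\E(t,x)-\E(t,x')|\lesssim|x-x'|\,\big(\mathcal M(t,x)+\mathcal M(t,x')\big).
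\]
Let $p=6/(6-\alpha)$ and $q=6/(4+\alpha)$. Then $\|\mathcal M(t)\|_{L^q}\lesssim\|\rho(t)\|_{L^p}\lesssim1$, by the Hardy--Littlewood--Sobolev inequality for $\alpha<1$ and by the Calder\'on--Zygmund inequality for $\alpha=1$. The spatial density of $\one_{\Phi(t)\Sc_L}$ is $O(1)$ in $L^1$ and $O(t^{-3})$ in $L^\infty$. By H\"older's inequality,
\[
\int_{\Sc_L}\mathcal M(t,\X(t,z))\,dz\le C_Lt^{-3/q}=C_Lt^{-2-\alpha/2}.
\]
It follows that $\int^\infty t\,\mathcal M(t,\X(t,z))\,dt<\infty$ on a Borel subset of $\Sc$ of full measure.

Take two points $z,z'$ of this subset with $\W^+z=\W^+z'$, and put $D=\X-\X'$. Then $|\ddot D|\le k(t)|D|$, where $\epsilon(t):=\int_t^\infty sk(s)\,ds\to0$. Also $\dot D\to0$ and $|D|\le|\Y-\Y'|+2t|\dot D|$. Integrating $\ddot D$ from infinity, we find that $\zeta(t)=\sup_{s\ge t}|\dot D(s)|$ satisfies
\[
\zeta(t)\le\frac{\epsilon(t)}t\sup_{s\ge t}|\Y-\Y'|+2\epsilon(t)\zeta(t).
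\]
Hence $t\dot D\to0$ and $D\to0$. Therefore $D(t)=\int_t^\infty(s-t)\ddot D\,ds$, so that $\sup_{s\ge t}|D|\le\epsilon(t)\sup_{s\ge t}|D|$. This forces $D=0$ for large $t$, and thus $z=z'$. Since an injective Borel map has a Borel inverse on its image, $(2)$ follows.

For $(3)$, dominated convergence gives, for $\varphi\in C_c(\R^6)$,
\[
\int\big(h\circ\W(t)^{-1}\big)\varphi=\int h\,\varphi(\W(t)z)\,dz\longrightarrow\int\big(h\circ(\W^+)^{-1}\big)\varphi .
\]
By $(2)$, all these functions have the same $L^2$ norm, so they converge strongly in $L^2$. They are nonnegative and have the same integral, so they also converge in $L^1$.
\end{proof}

\section{Characterization of the scattering set}\label{sec:tidal}

We now describe $\Sc$ without reference to the softened field. Define the \emph{tidal strength}
\[
G(t,x)=(\kappa*\rho(t))(x),\qquad \kappa(x)=|x|^{-1-\alpha}\langle x\rangle^{-1}.
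\]
For $t\ge1$,
\begin{align}
|\E(t,x)|&\lesssim tG(t,x)+t^{-1-\alpha},\label{eq:EG}\\
|\E(t,x)-\E(t,x')|&\le C_1(1+|x-x'|)\big(G(t,x)+G(t,x')\big).\label{eq:dEG}
\end{align}
The first bound follows by splitting the convolution at distance $t$. For the second, note that $|\chi\K|\lesssim\kappa$, while $\K^1=(1-\chi)\K$ satisfies
\[
|\K^1(y)-\K^1(y')|\lesssim|y-y'|\big(\langle y\rangle^{-2-\alpha}+\langle y'\rangle^{-2-\alpha}\big)\le|y-y'|\big(\kappa(y)+\kappa(y')\big).
\]

\begin{proposition}[Tidal criterion]\label{prop:tidal}
Let $\mathcal R=\{z:\int_1^\infty t\,G(t,\X(t,z))\,dt<\infty\}$.
\begin{enumerate}[$(1)$]
\item Let $\sigma$ be a finite measure on $\R^6$. Suppose that for some $\varepsilon>0$, all large $t$, all $x$ and all $r>0$,
\begin{equation}\label{eq:Morrey}
\sigma\big(\{z:|\X(t,z)-x|\le r\}\big)\le Ct^{-2-\varepsilon}r^{2+\alpha}.
\end{equation}
Then $\sigma$-almost every point belongs to $\mathcal R$.
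\item The sets $\Sc$ and $\mathcal R$ differ by a Lebesgue-null set.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma_t$ be the image of $\sigma$ under $\X(t,\cdot)$. Use \eqref{eq:Morrey} on the dyadic shells of radius at most $t^2$, and the total mass beyond. This gives
\begin{equation}\label{eq:kappa}
\|\kappa*\sigma_t\|_{L^\infty}\lesssim t^{-2-\varepsilon}\log t+t^{-4}.
\end{equation}
By Fubini's theorem, $\int G(t,\X(t,z))\,d\sigma(z)\le M\|\kappa*\sigma_t\|_{L^\infty}$, and $(1)$ follows.

For $\sigma=\one_{\Sc_L}dz$, the left side of \eqref{eq:Morrey} is at most $C_L\min\{1,(r/t)^3\}\le C_L(r/t)^{2+\alpha}$. Hence $\Sc\setminus\mathcal R$ is null.

For the converse, note that $\V$ is bounded along every trajectory in $\mathcal R$, by \eqref{eq:EG}. So $\mathcal R$ is a countable union of sets of the form
\begin{equation}\label{eq:ATL}
A=\Big\{z:\ \int_T^\infty t\,G(t,\X)\,dt\le\frac1{4C_1},\quad |\X(T)|\le L,\quad \sup_{t\ge T}|\V(t)|\le L\Big\}.
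\end{equation}
We claim that each such set satisfies \eqref{eq:free} for $t\ge2T$, with some constant. Let $z,z'\in A$ have the same position at time $t$, and put $D=\X-\X'$ and $\mathcal D=\sup_{[T,t]}|D|$. By \eqref{eq:dEG},
\[
\int_T^ts|\ddot D(s)|\,ds\le\tfrac12(1+\mathcal D).
\]
The Dirichlet Green function of $-d^2/ds^2$ on $[T,t]$, evaluated at $(s,s')$, lies between $0$ and $s'-T$. Since $|D(T)|\le2L$ and $D(t)=0$, we obtain $\mathcal D\le2L+\frac12(1+\mathcal D)$, that is, $\mathcal D\le4L+1$. Taylor's formula
\[
(t-T)\dot D(t)=-D(T)+\int_T^t(s-T)\ddot D(s)\,ds
\]
then gives $|\V(t)-\V'(t)|\le2(4L+1)/t$. This proves the claim.

Apply Lemma~\ref{lem:key} with $A_t=A$, and let its initial time tend to infinity. We find that $\int^\infty t|\mathbf R(t,\X)|\,dt<\infty$ for almost every $z\in A$. For such $z$, \eqref{eq:Wdot} and Gr\"onwall's inequality show that $\Y$ is bounded, and then that $\W(t)z$ converges.
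\end{proof}

\section{Convexity estimates and asymptotic velocities}\label{sec:cut}

Fix a unit vector $\omega$ and put $\beta=\alpha/2$. For a measure $\sigma$ on $\R^3$ and $a\in\R$, write
\[
\Pi_\sigma(a)=\int(\omega\cdot q-a)_+\,d\sigma(q).
\]
This function of $a$ determines the projection of $\sigma$ onto $\omega$. Formally, $t\,\Pi_{\mu_t}(a)$ is convex in $t$ up to the force across the plane $\omega\cdot x=at$. That force can be large when the plane passes through a galaxy, so we allow the plane to move. For $\epsilon>0$ and a Borel set $A\subset\R^6$, define
\begin{equation}\label{eq:Gamma}
\Gamma_A(t)=\int_A\big(\omega\cdot\X(t,z)-at\big)\,d\m(z)+\epsilon t\,\m(A)^2,\qquad \Gamma(t)=\sup_A\Gamma_A(t).
\end{equation}
Since $0\le\m(A)^2\le M\m(A)\le M^2$, we have
\begin{equation}\label{eq:sandwich}
\Pi_{\mu_t}(a)\le\frac{\Gamma(t)}t\le\Pi_{\mu_t}(a-\epsilon M)\le\Pi_{\mu_t}(a)+\epsilon M^2 .
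\end{equation}

\begin{lemma}[Almost convexity]\label{lem:convex}
There is a constant $C_*$, depending only on $\alpha$ and upper bounds for $M$, $\|f_0\|_{L^\infty}$ and $\En(f_0)$, such that
\[
\widetilde\Gamma(t)=\Gamma(t)-C_*\epsilon^{-1-\beta}t^{1-\beta}
\]
is convex on $(0,\infty)$ for all $\omega$, $a$ and $\epsilon$.
\end{lemma}

\begin{proof}
Fix $t>0$ and put $\Lambda=\epsilon t$. The law of $\omega\cdot\X(t)$ under $\m$ has no atoms. Hence the rank
\[
P(z)=\m\big(\{z':\omega\cdot\X(t,z')>\omega\cdot\X(t,z)\}\big)
\]
maps $\m$ to Lebesgue measure on $(0,M)$. Moreover, $\omega\cdot\X(t,z)=u(P(z))$ for $\m$-almost every $z$, with $u$ nonincreasing. Among sets of mass $p$, the functional $\Gamma_A(t)$ is largest for $A=\{P<p\}$. Therefore
\[
\Gamma(t)=\max_{0\le p\le M}\Big\{\int_0^p(u-at)\,dp'+\Lambda p^2\Big\}.
\]
Let $p_0$ be a maximizer and let $A=\{P<p_0\}$.

We first show that the density near the cut is low. Let $0<s<p_0$ and $0<s'<M-p_0$. Compare $p_0$ with $p_0-s$ and with $p_0+s'$. Since $u$ is monotone, this gives
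\[
u(p_0-s)-at+2\Lambda p_0\ge\Lambda s,\qquad u(p_0+s')-at+2\Lambda p_0\le-\Lambda s' .
\]
Subtracting, we obtain for almost all $z\in A$ and $z'\notin A$,
\begin{equation}\label{eq:gap}
|\X(t,z)-\X(t,z')|\ge\Lambda\,|P(z)-P(z')|.
\end{equation}

Next we estimate the force across the cut. As $\K$ is odd, the internal forces of $A$ cancel, and
\[
\ddot\Gamma_A(t)=\int_A\int_{A^c}\omega\cdot\K\big(\X(t,z)-\X(t,z')\big)\,d\m(z')\,d\m(z).
\]
Let $0<\varsigma\le1$. Pairs with $|P(z)-P(z')|\le\varsigma$ lie in the set $\{|P-p_0|\le\varsigma\}$, which has mass at most $2\varsigma$. By \eqref{eq:HLS} with $s=1+\alpha$ and by \eqref{eq:apriori}, they contribute $O(\varsigma^{1/3})$. By \eqref{eq:gap}, the other pairs contribute at most a constant times
\[
\Lambda^{-1-\alpha}\iint_{\substack{s,s'>0\\ \varsigma\le s+s'\le M}}\frac{ds\,ds'}{(s+s')^{1+\alpha}}\lesssim\Lambda^{-1-\alpha}\big(1+|\log\varsigma|\big).
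\]
For $\Lambda\ge1$ we choose $\varsigma=\Lambda^{-6}$. For $\Lambda\le1$ we simply bound the whole integral by a constant, using \eqref{eq:HLS}. In both cases,
\begin{equation}\label{eq:force}
|\ddot\Gamma_A(t)|\le C(\epsilon t)^{-1-\beta}.
\end{equation}

The function $\Gamma$ is locally Lipschitz. We have shown that at each time $t$ it is touched from below by a $C^2$ function $\Gamma_A$ satisfying \eqref{eq:force} at that time. Take $C_*=C/(\beta(1-\beta))$. Then
\[
\liminf_{h\to0}\frac{\widetilde\Gamma(t+h)+\widetilde\Gamma(t-h)-2\widetilde\Gamma(t)}{h^2}\ge0\qquad\text{for every }t>0.
\]
A continuous function with this property is convex.
\end{proof}

\begin{proposition}[Asymptotic velocity distribution]\label{prop:mu}
The measures $\mu_t$ converge weakly to a measure $\mu$, and $m_2(\mu_t)\to m_2(\mu)<\infty$. Moreover, suppose that $T\ge1$, $a_0>0$, and $\rho(T)$ is supported in $\{|x|\le a_0T/2\}$. Then, for $t\ge T$ and $R\ge a_0$,
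\begin{equation}\label{eq:tail}
\int(\omega\cdot q-R)_+^2\,d\mu_t\le2\int(\omega\cdot q-R/2)_+^2\,d\mu+CR^{-\beta},
\end{equation}
where $C$ has the same dependence as $C_*$.
\end{proposition}

\begin{proof}
By \eqref{eq:apriori}, $m_2(\mu_t)$ is bounded for $t\ge1$. Hence the convex function $\widetilde\Gamma$ is $O(t)$, and $\Gamma(t)/t$ has a finite limit. By \eqref{eq:sandwich}, the upper and lower limits of $\Pi_{\mu_t}(a)$ differ by at most $\epsilon M^2$. As $\epsilon$ is arbitrary, $\Pi_{\mu_t}(a)$ converges for every $\omega$ and $a$. The family $(\mu_t)_{t\ge1}$ is tight, and any two of its limit points therefore have the same one-dimensional projections. They coincide by the Cram\'er--Wold theorem. Thus $\mu_t$ converges weakly to some $\mu$, with $m_2(\mu)<\infty$ and $\Pi_{\mu_t}\to\Pi_\mu$.

For $a\ge a_0$, take $\epsilon=a/(2M)$. By \eqref{eq:sandwich}, $\Gamma(T)=0$ and $\lim_{t\to\infty}\widetilde\Gamma(t)/t\le\Pi_\mu(a/2)$. Convexity gives $\widetilde\Gamma(t)\le t\,\Pi_\mu(a/2)$ for $t\ge T$. Hence
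\[
\Pi_{\mu_t}(a)\le\Pi_\mu(a/2)+Ca^{-1-\beta}.
\]
Integrating over $a\ge R$ yields \eqref{eq:tail}. Applied to the six coordinate directions, \eqref{eq:tail} shows that $|q|^2$ is uniformly integrable with respect to $\mu_t$. So the second moments converge.
\end{proof}

\section{Proof of modified scattering}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part $(1)$ is Proposition~\ref{prop:mu}. For part $(2)$, define
\[
f^+=f_0\circ(\W^+)^{-1}.
\]
Since $f_A(t)\circ\Pref(t)=(f_0\one_A)\circ\W(t)^{-1}$, the limit \eqref{eq:scat} is Proposition~\ref{prop:wave}\,(3). The bound \eqref{eq:rem} follows from Proposition~\ref{prop:wave}\,(1) and the boundedness of $f_0$.

To prove \eqref{eq:Dollard}, observe that $t^{1+\alpha}\E(t,tq)=(\K*\mu_t)(q)$. The kernel $\K$ is the sum of a bounded continuous function and a function of arbitrarily small $L^1$ norm. Hence $\K*\mu_t\to\A_\infty$ in $L^1_{\mathrm{loc}}$. On $\Sc_L$, both $\X(t)/t$ and $\V(t)$ converge pointwise to $\V^+$, by \eqref{eq:xi}. Their laws under Lebesgue measure have uniformly bounded densities and supports for $t\ge L$. Approximating $\A_\infty$ in $L^1_{\mathrm{loc}}$ by continuous functions, we deduce that
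\[
t^{1+\alpha}\E(t,\X(t))\to\A_\infty(\V^+)\quad\text{and}\quad\A_\infty(\V(t))\to\A_\infty(\V^+)\qquad\text{in }L^1(\Sc_L).
\]
Now $\frac d{dt}(\X-t\V)=-t\E(t,\X)$ and $\X-t\V=\Y+\xi(t,\V)-t\V$, with $\Y$ bounded on $\Sc_L$. Integrate in time, divide by $\ell(t)$, and change variables by $\W(t)$. This gives
\[
\iint_{\W(t)\Sc_L}\Big|\frac{\xi(t,v)-tv}{\ell(t)}+\A_\infty(v)\Big|\,dx\,dv\longrightarrow0 .
\]
By Proposition~\ref{prop:wave}, the indicator function of $\W(t)\Sc_L$ converges in $L^1$ to that of $\W^+\Sc_L$. The latter sets exhaust $\R^6$ up to a null set, and \eqref{eq:Dollard} follows.

For part $(3)$, the sets $\Sc_L$ satisfy $\|\rho_{\Sc_L}(t)\|_{L^\infty}\le C_Lt^{-3}$. Conversely, assume \eqref{eq:faster}. The $\rho_A(t)$-mass of a ball of radius $r$ is at most
\[
\min\big\{M,\ Cr^3\|\rho_A(t)\|_{L^\infty}\big\}\lesssim\big(r^3\|\rho_A(t)\|_{L^\infty}\big)^{\frac{2+\alpha}3}\lesssim t^{-2-\varepsilon\frac{2+\alpha}3}\,r^{2+\alpha}.
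\]
Proposition~\ref{prop:tidal}, with $\sigma=\one_A\m$, then shows that $\m(A\setminus\Sc)=0$. If $A=\R^6$, then \eqref{eq:kappa} bounds $G$ itself, uniformly in $x$. By \eqref{eq:EG}, the whole support of $f_0$ lies in a single set of the form \eqref{eq:ATL}. That set satisfies \eqref{eq:free}, so $\|\rho(t)\|_{L^\infty}\lesssim t^{-3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radial}]
The density $\rho(t)$ is radial, so $|\E(t,x)|\le C_2|x|^{-1-\alpha}$. For $\alpha=1$ this is Newton's theorem. For $\alpha<1$ it holds because the average of $|x-y|^{-1-\alpha}$ over any sphere $|y|=s$ is $O(|x|^{-1-\alpha})$. Hence $r(t)=|\X(t)|$ satisfies $\ddot r\ge-C_2r^{-1-\alpha}$, and the quantity
\[
\tfrac12\dot r^2-\tfrac{C_2}\alpha r^{-\alpha}
\]
is nondecreasing while $\dot r>0$. If this quantity and $\dot r$ are both positive at some time, then $\dot r$ is bounded below by a positive constant from then on. Otherwise $\dot r\le Cr^{-\alpha/2}$ at all times, which gives $r\le C\langle t\rangle^{2/(2+\alpha)}$ uniformly on the support of $f_0$.

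It remains to show that almost every particle of the first kind scatters. Such a particle belongs to one of the rotation-invariant sets
\[
A=\{z\in\operatorname{supp}f_0:\ |\X(t,z)|\ge t/L\ \text{ for all }t\ge L\}.
\]
On $A$ we have $|\E(t,\X)|\lesssim t^{-1-\alpha}$, and so $|\V-\X/t|\lesssim\ell(t)/t\lesssim t^{-\alpha/2}$. Conservation of angular momentum bounds the tangential velocity by $C/t$. Therefore $\|\rho_A(t)\|_{L^\infty}\lesssim t^{-2-\alpha/2}$. Since $\rho_A$ is radial and supported in $|x|\ge t/L$, a ball of radius $r$ also has $\rho_A$-mass $O(r^2/t^2)$. Its mass is thus at most a constant times
\[
\big(t^{-2-\alpha/2}r^3\big)^\alpha\big(t^{-2}r^2\big)^{1-\alpha}=t^{-2-\alpha^2/2}\,r^{2+\alpha}.
\]
Proposition~\ref{prop:tidal} gives $\m(A\setminus\Sc)=0$. The formula for $\mu$ follows, because $\X/t\to\V^+$ on $\Sc$, while $\X/t\to0$ for $\m$-almost every other particle.
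\end{proof}

\section{Binding energy and stability of receding galaxies}\label{sec:galaxies}

In this section $\lambda=-1$. We first verify \eqref{eq:b}. Finiteness of $b(m)$ follows from \eqref{eq:53}--\eqref{eq:HLS}. It is positive because $\En(g(x/l,lv))<0$ for large $l$. The rescaling $g\mapsto g(x/l,v/k)$ multiplies the mass by $s=(lk)^3$. If $k^2=sl^{-\alpha}$, it multiplies both parts of the energy by $sk^2=s^\gamma$. This proves \eqref{eq:b}.

We also need the formula
\begin{equation}\label{eq:Binf}
\B(\sigma)=\inf\sum_{c}b(\sigma(c)),
\end{equation}
where the infimum is over finite Borel partitions $\{c\}$ of $\R^3$ with $\sigma(\partial c)=0$. The inequality $\le$ holds for every partition, since $b$ is superadditive. For the reverse inequality, partition a large cube by a fine generic grid, and add its exterior as one more cell. If $c(q)$ denotes the cell containing $q$, then dominated convergence along such partitions gives
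\[
\sum_c\sigma(c)^\gamma=\int\sigma(c(q))^{\gamma-1}d\sigma\longrightarrow\int\sigma(\{q\})^{\gamma-1}d\sigma .
\]
It follows from \eqref{eq:Binf} that $\B$ is upper semicontinuous under weak convergence.

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $I(t)=\frac12\iint|x|^2f=\frac12t^2m_2(\mu_t)$, and write $\En=\En(f_0)$. The virial identity reads
\[
\ddot I=2\En-(2-\alpha)U,
\]
so $\ddot I$ is bounded. For every $h>0$,
\begin{equation}\label{eq:Tauber}
\frac{\dot I(t)}t=\frac{I(t+ht)-I(t)}{ht^2}+O(h).
\end{equation}
Since $I/t^2\to\frac12m_2(\mu)$, this implies $\dot I/t\to m_2(\mu)$. Integrating the virial identity gives the last limit in \eqref{eq:virial}. As $U\le0$, we also obtain $\En_{\mathrm b}\ge0$. The first limit follows from
\begin{equation}\label{eq:int}
\mathcal T+U=\En-\frac{\dot I}t+\frac I{t^2},
\end{equation}
and the second is a consequence of the other two.

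For the upper bound in \eqref{eq:binding}, take a partition as in \eqref{eq:Binf} with $\sigma=\mu$, and put
\[
g_c(t,x,v)=f(t,x,v+x/t)\,\one_c(x/t).
\]
Then $0\le g_c\le F$ and $\iint g_c=\mu_t(c)$. We claim that
\begin{equation}\label{eq:decouple}
\mathcal T(t)+U(t)=\sum_c\En(g_c(t))+o(1).
\end{equation}
The error is the interaction energy between different cells. Pairs at distance greater than $ht$ contribute at most $M^2(ht)^{-\alpha}$. For each remaining pair, both rescaled positions lie in the closed $h$-neighborhood $Z_h$ of $\bigcup_c\partial c$. By \eqref{eq:HLS}, these pairs contribute $O(\mu_t(Z_h)^{2-5\alpha/6})$. Since $\limsup_t\mu_t(Z_h)\le\mu(Z_h)$, and $\mu(Z_h)\to0$ as $h\to0$, the claim follows.

Now $\En(g_c)\ge-b(\mu_t(c))$, so \eqref{eq:decouple} gives $\En_{\mathrm b}\le\sum_cb(\mu(c))$. Taking the infimum proves \eqref{eq:binding}. The last assertion of the theorem follows from $-\En\le\En_{\mathrm b}$ and $\B(\mu)\le c_0M\max_q\mu(\{q\})^{\gamma-1}$.
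\end{proof}

The idea behind Theorem~\ref{thm:multi} is simple. By Lemma~\ref{lem:convex}, the distribution $\mu_t$ can only spread. Spreading costs kinetic energy, and by \eqref{eq:binding} nearly optimal galaxies have almost none to release.

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Take any sequence of solutions $f^n$ satisfying the hypotheses with $\eta_n\to0$ and initial times $T_n$, and take any $t_n\ge T_n$. It suffices to verify the conclusions, at the times $t_n$, along a subsequence. Let $\mu^n_t$, $\mu^n$, $\En^n$ and $\En^n_{\mathrm b}$ be the quantities associated with $f^n$, and put
\[
\nu=\sum_jM_j\delta_{v_j}.
\]
For large $n$, the supports of the $N$ galaxies are at distance at least $dT_n/2$ from each other. Hence $f^n\le F$, the measures $\mu^n_{T_n}$ converge weakly to $\nu$, and
\begin{equation}\label{eq:En}
\En^n\longrightarrow\tfrac12m_2(\nu)-\B(\nu).
\end{equation}
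In particular, the constants in \eqref{eq:apriori}, Lemma~\ref{lem:convex} and \eqref{eq:tail} are independent of $n$.

\smallskip
\emph{Step 1: the distribution can only spread.} We claim that for each $\omega$ and $a$, uniformly in $t\ge T_n$,
\begin{equation}\label{eq:order}
\Pi_\nu(a)-o(1)\le\Pi_{\mu^n_t}(a)\le\max\{\Pi_\nu(a),\Pi_{\mu^n}(a)\}+o(1).
\end{equation}
All these functions are uniformly Lipschitz in $a$, so we may assume that $a\ne\omega\cdot v_j$ for all $j$. Fix $\epsilon>0$ with $4\epsilon M_*<\min_j|\omega\cdot v_j-a|$.

Adding a set $Z$ to $A$ increases $\epsilon\,\m(A)^2$ by at most $2\epsilon\,\m(\R^6)\,\m(Z)$. Therefore, for large $n$, the supremum in \eqref{eq:Gamma} at time $T_n$ is attained when $A$ consists of the galaxies with $\omega\cdot v_j>a$. Since $\Gamma\ge\Gamma_A$ with equality at $T_n$, the right derivative of $\widetilde\Gamma$ satisfies
\[
\widetilde\Gamma'_+(T_n)\ge\dot\Gamma_A(T_n)-o(1)\ge\Pi_\nu(a)-o(1).
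\]
By convexity, for $t\ge T_n$,
\[
\widetilde\Gamma(T_n)+(t-T_n)\widetilde\Gamma'_+(T_n)\le\widetilde\Gamma(t)\le\widetilde\Gamma(T_n)+(t-T_n)\lim_{s\to\infty}\frac{\widetilde\Gamma(s)}s .
\]
By \eqref{eq:sandwich}, $\widetilde\Gamma(t)/t=\Pi_{\mu^n_t}(a)+O(\epsilon)+o(1)$ uniformly in $t\ge T_n$. Dividing the last display by $t$, and letting $n\to\infty$ and then $\epsilon\to0$, we obtain \eqref{eq:order}.

\smallskip
\emph{Step 2: identification of the final state.} By Theorem~\ref{thm:cluster},
\begin{equation}\label{eq:balance}
\tfrac12m_2(\mu^n)=\En^n+\En^n_{\mathrm b}\le\En^n+\B(\mu^n),
\end{equation}
and the right side is bounded. Passing to a subsequence, $\mu^n$ converges weakly to a measure $\mu^*$ of mass $M_*$. Letting $t\to\infty$ in \eqref{eq:order}, we get $\Pi_{\mu^*}\ge\Pi_\nu$ for every direction $\omega$. Taking $a\to-\infty$ for the directions $\pm\omega$, we see that $\mu^*$ and $\nu$ have the same mean.

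Let $u$ and $\bar u$ be the nonincreasing rearrangements on $(0,M_*)$ of $\omega\cdot q$ under $\mu^*$ and $\nu$, respectively. We have $\int_0^pu=\inf_a\{ap+\Pi_{\mu^*}(a)\}$, and likewise for $\bar u$. So the function $p\mapsto\int_0^p(u-\bar u)$ is nonnegative, and it vanishes at both endpoints. As $\bar u$ is a nonincreasing step function, summation by parts gives $\int\bar u(u-\bar u)\ge0$. Hence
\[
\int(u-\bar u)^2\le\int u^2-\int\bar u^2 .
\]
Summing over an orthonormal basis that contains $\omega$, we find
\begin{equation}\label{eq:W2}
\int(u-\bar u)^2\le\Delta:=m_2(\mu^*)-m_2(\nu)\qquad\text{for every }\omega .
\end{equation}

Now take $\omega=\omega_0$. Let $S_1,\dots,S_N$ be the disjoint slabs $\{|\omega_0\cdot(q-v_j)|<d/2\}$, and let $S_0$ be the complement of their union. Put $\theta_0=\mu^*(S_0)$. For $j\ge1$, let $\theta_j$ be the measure of the set of $p$ for which
\[
|u(p)-\omega_0\cdot v_j|<d/2\quad\text{but}\quad\bar u(p)\ne\omega_0\cdot v_j .
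\]
The numbers $\theta_0,\dots,\theta_N$ are the measures of disjoint sets on which $|u-\bar u|\ge d/2$. So \eqref{eq:W2} gives $\sum_{j\ge0}\theta_j\le4\Delta/d^2$. Moreover, $\mu^*(S_j)\le M_j+\theta_j\le M_*$ for $j\ge1$. As $b$ is superadditive and convex,
\[
\B(\mu^*)\le\sum_{j=0}^Nb(\mu^*(S_j))\le\B(\nu)+\frac{4b'(M_*)}{d^2}\,\Delta .
\]
On the other hand, \eqref{eq:En}, \eqref{eq:balance}, Fatou's lemma and the upper semicontinuity of $\B$ give
\[
\tfrac12\Delta\le\B(\mu^*)-\B(\nu).
\]
Since $d^2>8b'(M_*)$, we conclude that $\Delta=0$. By \eqref{eq:W2}, $\mu^*$ and $\nu$ have the same projections, so $\mu^*=\nu$.

Returning to \eqref{eq:balance}, we now see that
\[
m_2(\mu^n)\to m_2(\nu),\qquad \B(\mu^n)\to\B(\nu).
\]
Let $O_j$ be a small ball centered at $v_j$. Then $\mu^n(O_j)\to M_j$, and the mass outside these balls tends to zero. The contribution of $O_j$ to $\B(\mu^n)$ is at most $b(\mu^n(O_j))$, so it must converge to $b(M_j)$. It is also at most
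\[
c_0\,\mu^n(O_j)\max_{q\in O_j}\mu^n(\{q\})^{\gamma-1}.
\]
Therefore the largest atom of $\mu^n$ in $O_j$ has mass tending to $M_j$. This is the last assertion of the theorem.

\smallskip
\emph{Step 3: finite times.} By Step 2 and \eqref{eq:order}, $\mu^n_{s_n}\to\nu$ weakly for every sequence $s_n\ge T_n$. By \eqref{eq:tail} and the convergence of $m_2(\mu^n)$, the second moments converge too. Thus $I(t)/t^2\to\frac12m_2(\nu)$ uniformly in $t\ge T_n$. From \eqref{eq:Tauber}, \eqref{eq:int} and \eqref{eq:En}, we obtain
\[
\mathcal T(t_n)+U(t_n)\longrightarrow-\sum_jb(M_j).
\]
Consider the partition formed by the balls $c_j=\{|q-v_j|<d/2\}$ and the complement of their union. The proof of \eqref{eq:decouple} used only the weak convergence of the rescaled densities, the bound \eqref{eq:apriori}, and the fact that time tends to infinity. It therefore applies to $f^n(t_n)$.

Each term in \eqref{eq:decouple} is at least $-b(\mu^n_{t_n}(c))$, and $\mu^n_{t_n}(c_j)\to M_j$. Hence $\En(g_{c_j}(t_n))\to-b(M_j)$ for every $j$. Finally, $\int_{c_j}|q-v_j|^2d\mu^n_{t_n}\to0$. So replacing the velocity shift $x/t_n$ in $g_{c_j}$ by $v_j$ changes the energy by $o(1)$. This gives $\En(f^n_j(t_n))\to-b(M_j)$ and completes the proof.
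\end{proof}

\end{document}
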